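\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newcommand{\C}{\mathbb{C}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title{Real-analytic integrable systems on the sphere admitting integrals of
arbitrary degree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Yehia showed that Valent's systems with cubic and quartic integrals belong to
families with up to 21 parameters. In this note we construct, for every
$n\geq 3$, a family of geodesic flows with an integral of degree $n$ which
depends on an arbitrary function. The metrics are real-analytic on the whole
two-sphere and have non-closed geodesics. Every polynomial integral is a
polynomial in the energy and the integral of degree $n$.

For $n=3,4$ these systems are not special cases of Yehia's. For $n\geq 5$
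they appear to be the first analytic systems on a closed surface whose lowest
complementary integral has degree $n$. The earlier examples, due to Kiyohara,
are not analytic and have only closed geodesics.

The same method raises the degree of any polynomial integral of an analytic
metric on the sphere. It also gives superintegrable analytic metrics with no
complementary integral below a prescribed degree.
\end{abstract}

\section{Introduction}

Two-dimensional mechanical systems with a complementary integral of degree
higher than two have mostly been found by solving an ansatz in closed form.
Yehia \cite{ycom} showed that the cubic and quartic systems of Valent
\cite{val3,val4} are special cases of his own. The largest of those are a
cubic system with 11 parameters \cite{ycubic} and the quartic ``master''
system with 21 parameters \cite{ymaster}. Later quartic families have up to
16 parameters \cite{yh}. Systems of this kind which are regular on the
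sphere, such as those of Kovalevskaya, Goryachev--Chaplygin and
Dullin--Matveev \cite{dm}, give integrable geodesic flows by the Maupertuis
principle.

Locally there are metrics with integrals of every degree \cite{ten}. Whether
the lowest degree of a complementary integral can exceed four on the sphere
was asked by Bolsinov, Kozlov and Fomenko \cite{bkf}. Kiyohara \cite{kiy}
constructed smooth metrics, depending on free functions, with an integral of
any degree, and Matveev \cite{mat} proved that they have none of lower
degree. These metrics have constant curvature on a proper open subset, so
they are not analytic. All their geodesics are closed. Superintegrable
metrics on the sphere with integrals of higher degree are also known
\cite{ms,nov,valz,dmps}, but they are metrics of revolution and thus have a
linear integral. We know of no earlier metric on a closed surface with lowest
degree at least five which is analytic, and of none which has a non-closed
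geodesic.

Our main result, Theorem \ref{main}, provides metrics with both properties in
every degree $n\geq 3$. They are obtained by deforming an \emph{arbitrary}
analytic sphere of revolution that has a non-closed geodesic. Theorems
\ref{raise} and \ref{super} apply the same deformation to other initial
metrics. Section 5 compares the results with the known systems.

The tools come from soliton theory. Our deformations are flows of the
dispersionless Veselov--Novikov hierarchy, whose relation to the eikonal
equation is described in \cite{km}, and additional symmetries in the sense of
Orlov and Schulman \cite{os}. The functions $E,\xi$ below are the usual
canonical pair of a dispersionless hierarchy, and an integral plays the role
of a string equation \cite{tt}. Agapov, Bialy and Mironov \cite{abm} earlier
used the Cauchy--Kovalevskaya theorem to deform Liouville metrics on the
torus into integrable magnetic systems. Our contribution is to solve the
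flows on the whole sphere and to determine exactly how they act on polynomial
integrals. No result from soliton theory is assumed.

\section{The method}

\subsection{Integrals in isothermal coordinates}

Let $S^{2}=\C\cup \{\infty \}$. By uniformization, a real-analytic metric on
$S^{2}$ can be written as $g=4\lambda \,dz\,d\bar{z}$, with any chosen point
at $\infty $. Its Lagrangian is
\begin{equation}
L=2\lambda \,\dot{z}\dot{\bar{z}},\qquad \lambda =\frac{a}{(1+|z|^{2})^{2}},
\label{L}
\end{equation}
where $a$ is a positive analytic function on $S^{2}$. Let $p$ be the momentum
conjugate to $z$, so that the Liouville form is
$\alpha =p\,dz+\bar{p}\,d\bar{z}$ and the energy is $H=p\bar{p}/2\lambda $.
We work on the level $\Sigma =\{2H=1\}$, where $\bar{p}=\lambda /p$. The
geodesic flow on $\Sigma $ is the Reeb flow of $\alpha $.

We write the fibrewise Fourier series of an analytic function on $\Sigma $ as
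a Laurent series $f=\sum_{j}f_{j}(z,\bar{z})p^{j}$. This extends $f$
holomorphically in $p$ to a neighbourhood of $\Sigma $ over $\C$, and partial
derivatives always refer to this extension. The Poisson bracket of two such
functions is
\[
\{f,h\}=f_{p}h_{z}-f_{z}h_{p}.
\]
The real Hamiltonian vector field $X$ of $p\bar{p}-\lambda $ acts on
$\Sigma $ by
\begin{equation}
Xf=p\bigl(f_{\bar{z}}-\{\lambda /p,f\}\bigr)
=\sum_{j}\bigl(\partial _{\bar{z}}f_{j}+\lambda \,\partial _{z}f_{j+2}
+(j+2)\lambda _{z}f_{j+2}\bigr)p^{j+1}.  \label{X}
\end{equation}
Thus $f$ is an integral if and only if $Xf=0$.

A \emph{polynomial integral of degree} $d$ will mean a smooth real integral
on $\Sigma $ with $f_{d}\not\equiv 0$ and $f_{j}=0$ for $j>d$. By reality,
also $f_{j}=0$ for $j<-d$. These are exactly the restrictions to $\Sigma $ of
the integrals polynomial in the momenta, because the even and odd parts of
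$f$ become homogeneous polynomials when powers of $2H$ are inserted. By
(\ref{X}), in any conformal chart the coefficients $f_{d},f_{d-1},\dots $
successively solve Cauchy--Riemann equations with analytic right-hand sides.
Hence polynomial integrals are analytic. The momentum conjugate to $1/z$ is
$-z^{2}p$, so
\begin{equation}
f_{j}=O(|z|^{2j})\qquad (z\rightarrow \infty ).  \label{growth}
\end{equation}

Let $\mathcal{R}$ be the ring of formal series $\sum_{j\leq d}f_{j}p^{j}$,
with $d$ arbitrary and with smooth coefficients on $\C$. The first part of
the next lemma goes back to Birkhoff and Kolokoltsov \cite{kol}.

\begin{lemma}
\label{liou}If $f\in \mathcal{R}$ and $Xf=0$, then the leading coefficient of
$f$ is an entire function of $z$. If moreover every coefficient tends to $0$
as $z\rightarrow \infty $, then $f=0$.
\end{lemma}

\begin{proof}
Use the highest term of (\ref{X}) and Liouville's theorem.
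\end{proof}

\begin{lemma}
\label{comm}If $g$ has a non-closed geodesic, then $\{f,h\}=0$ for any two
polynomial integrals $f,h$.
\end{lemma}

\begin{proof}
Otherwise the map $(f,h):\Sigma \rightarrow \mathbb{R}^{2}$ has rank two
somewhere, and by Sard's theorem it attains a regular value. Near a component
of the corresponding level, the level curves form a circle bundle over a
disc, and each circle is a closed orbit. The period of an orbit is
$\oint \alpha $, and $d\alpha $ vanishes on any surface made of orbits. So
all these orbits have the same period $T$. The time-$T$ map is analytic and
equals the identity on an open set, hence everywhere. Then all geodesics are
closed.
\end{proof}

\subsection{Two complex integrals}

The following lemma is proved in the Appendix.

\begin{lemma}
\label{eik}There are a number $R$ with $R^{2}\geq \max \lambda $ and an
analytic function $\sigma $ on $S^{2}\times \{R\leq |E|\leq \infty \}$ such
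that $S=Ez+\sigma $ satisfies
\begin{equation}
S_{z}S_{\bar{z}}=\lambda .  \label{HJ}
\end{equation}
The function $\sigma $ is holomorphic and odd in $E$, vanishes for
$z=\infty $ and for $E=\infty $, and satisfies $|\sigma _{z}|\leq R/8$.
\end{lemma}

For $|p|\geq 2R$ we define $E$ and $\xi $ as functions of $z,\bar{z},p$ by
\begin{equation}
p=S_{z},\qquad \xi =S_{E}.  \label{gen}
\end{equation}
By Rouch\'{e}'s theorem the first equation has exactly one root $E$. It is
simple, and $|E-p|\leq R/8$. The functions $E-p$ and $\xi -z$ are analytic on
$S^{2}\times \{2R\leq |p|\leq \infty \}$ and vanish at $p=\infty $. They are
respectively odd and even in $p$. In particular $E,\xi \in \mathcal{R}$.
Since $\sigma $ vanishes at $z=\infty $ and the vector field $\partial _{z}$
has a double zero there, we have, uniformly in $p$,
\begin{equation}
E-p=O(|z|^{-2}),\qquad \xi -z=O(|z|^{-1})\qquad (z\rightarrow \infty ).
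\label{decay}
\end{equation}

Differentiation of (\ref{gen}) gives Jacobi's theorem in the following form.
If $S$ depends on a parameter $\mu $, and $A$ denotes $S_{\mu }$ expressed
through $p$, then
\begin{equation}
\{E,\xi \}=1,\qquad \partial _{\mu }E=\{A,E\},\qquad
\partial _{\mu }\xi =\{A,\xi \}.  \label{jac}
\end{equation}
For $\mu =\bar{z}$ we have $A=\lambda /p$, and so $XE=X\xi =0$.

By a \emph{symbol} we mean a polynomial in $\xi $ whose coefficients are
formal series $\sum_{j\leq d}c_{j}E^{j}$ with $c_{j}\in \C$. Substituting the
series for $E$ and $\xi $ embeds the ring of symbols in $\mathcal{R}$. A
leading term $q(\xi )E^{d}$ becomes the leading term $q(z)p^{d}$. By
(\ref{jac}), the bracket of two symbols is
$\hat{f}_{E}\hat{h}_{\xi }-\hat{f}_{\xi }\hat{h}_{E}$.

\begin{lemma}
\label{symb}Every polynomial integral $f$ of degree $d$ is given by a symbol
\[
\hat{f}=\sum_{j\leq d}q_{j}(\xi )E^{j},\qquad \deg q_{j}\leq 2d,\qquad
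q_{d}=f_{d}.
\]
\end{lemma}

\begin{proof}
By (\ref{growth}), all coefficients of $f$ are $O(|z|^{2d})$. By Lemma
\ref{liou}, $f_{d}$ is a polynomial $q_{d}(z)$ of degree at most $2d$. The
series $f-q_{d}(\xi )E^{d}$ is annihilated by $X$, has lower order in $p$,
and again has coefficients $O(|z|^{2d})$. Now repeat the argument.
\end{proof}

\subsection{The deformation}

We let $\lambda $ depend on a parameter $t$, which is not the time of motion.
The deformation is determined by one of the two functions
\begin{align}
\Gamma &=\xi E\,\frac{(1+tE^{k})^{1/r}-1}{kt},
&& r\in \{1,2\},\quad k\geq 2\text{ even},  \label{GA} \\
\Gamma &=E^{m}/m, && m\geq 3\text{ odd}.  \label{GB}
\end{align}
In both cases $\Gamma $ is affine in $\xi $ and odd in $E$. It is holomorphic
for $|E|\leq 5R$ and small $|t|$, and its Taylor coefficients in $t$ are
polynomials in $\xi ,E$.

Expand $\Gamma (\xi ,E)=\sum_{j\text{ odd}}G_{j}p^{j}$ in the annulus
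$2R<|p|<4R$. The coefficients $G_{j}$ depend on $\lambda $ through $S$. The
equation of the deformation is
\begin{equation}
\partial _{t}\lambda =2\re\,\partial _{z}(\lambda G_{1}).  \label{flow}
\end{equation}

\begin{proposition}
\label{exist}For every analytic metric $g_{0}$ on $S^{2}$, equation
(\ref{flow}) has a solution $g_{t}$, $|t|<\varepsilon $, consisting of
analytic metrics on $S^{2}$. The number $R$ can be taken independent of $t$,
and $a$ and $\sigma $ are jointly analytic in $t$ and their other arguments.
\end{proposition}

This is also proved in the Appendix. We write $\Sigma _{t}$ for the energy
level of $g_{t}$ and put
\[
G=\sum_{j\geq 1}G_{j}p^{j},\qquad
K=G+\sum_{j\geq 1}\bar{G}_{j}\lambda ^{j}p^{-j}.
\]
The series $K$ converges for $\lambda /4R<|p|<4R$, and $K=2\re G$ on
$\Sigma _{t}$.

\begin{proposition}
\label{conj}There is an analytic family of diffeomorphisms
$\Psi _{t}:\Sigma _{0}\rightarrow \Sigma _{t}$ which conjugate the geodesic
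flows and preserve their time. If $f(0)$ is an analytic integral of $g_{0}$,
then $f(t)=f(0)\circ \Psi _{t}^{-1}$ satisfies
\begin{equation}
\partial _{t}f=\{K,f\}.  \label{transport}
\end{equation}
\end{proposition}

\begin{proof}
We first check that $K$ is analytic over $z=\infty $ too. Since $\Gamma $ is
affine in $\xi $, we have $\Gamma (\xi ,E)=zu+v$ with $u,v$ analytic on
$S^{2}\times \{2R<|p|<4R\}$. By Cauchy's formula $G=zp\,u^{+}+p\,v^{+}$, with
$u^{+},v^{+}$ analytic on $S^{2}\times \{|p|<4R\}$. The functions $p$ and
$zp$ are analytic on $T^{\ast }S^{2}$, and $|p|\leq R$ on $\Sigma _{t}$.
Hence $K$ is analytic on all of $\Sigma _{t}$, and analytic in $t$.

As $X\Gamma (\xi ,E)=0$, formula (\ref{X}) gives
$XG=\partial _{z}(\lambda G_{1})$. The field $X$ is real, so (\ref{flow})
says that
\begin{equation}
XK=\partial _{t}\lambda .  \label{XK}
\end{equation}

Extend $K$ from $\Sigma _{t}$ to a real function $\tilde{K}$, homogeneous of
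degree one in the momenta. Let $Y$ be its Hamiltonian field, and let
$\Psi _{t}$ be the flow of $-Y$. By homogeneity $\Psi _{t}$ exists for all
$|t|<\varepsilon $ and preserves $\alpha $. On $\Sigma _{t}$ we have
\[
(\partial _{t}-Y)(p\bar{p}-\lambda )=-\partial _{t}\lambda +XK=0.
\]
So $\Psi _{t}$ maps $\Sigma _{0}$ onto $\Sigma _{t}$ and conjugates the Reeb
flows.

Finally, $(\partial _{t}-Y)f=0$ on $\Sigma _{t}$. Since $\tilde{K}-K$
vanishes on $\Sigma _{t}$, the Hamiltonian fields of $\tilde{K}$ and $K$
differ there by a multiple of $X$. As $Xf=0$, this gives (\ref{transport}).
\end{proof}

The next proposition reduces the transport of polynomial integrals to an
equation which does not involve the metric.

\begin{proposition}
\label{key}Let $f(0)$ be a polynomial integral of $g_{0}$. Let $\hat{f}(t)$
be a symbol, polynomial in $t$, such that $\hat{f}(0)$ is the symbol of
$f(0)$ and, as power series in $t$,
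\begin{equation}
\partial _{t}\hat{f}=\Gamma _{E}\hat{f}_{\xi }-\Gamma _{\xi }\hat{f}_{E}.
\label{symflow}
\end{equation}
Then $f(t)=f(0)\circ \Psi _{t}^{-1}$ is a polynomial integral of $g_{t}$ with
symbol $\hat{f}(t)$. In the case (\ref{GB}), any
$t_{0}\in (-\varepsilon ,\varepsilon )$ can replace $0$ as the initial value.
\end{proposition}

\begin{proof}
Let $N$ be $\partial _{t}S=\partial _{t}\sigma $, expressed through $p$. We
claim that
\begin{equation}
N=K-\Gamma (\xi ,E).  \label{N}
\end{equation}
Both sides contain only negative powers of $p$.

Their coefficients tend to $0$ as $z\rightarrow \infty $. For $N$ this holds
because $\sigma $ vanishes at $z=\infty $. For the right-hand side,
(\ref{decay}) gives $\Gamma (\xi ,E)-\Gamma (z,p)\rightarrow 0$. Hence
$G_{j}\rightarrow 0$ for $j<0$, and $\bar{G}_{j}\lambda ^{j}=O(|z|^{1-4j})$
for $j>0$.

Since $XE=0$, in the variables $z,\bar{z},E$ we have
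$X=S_{z}\partial _{\bar{z}}+S_{\bar{z}}\partial _{z}$. Differentiating
(\ref{HJ}) in $t$ therefore gives $XN=\partial _{t}\lambda $. By (\ref{XK}),
the right-hand side of (\ref{N}) satisfies the same equation. Lemma
\ref{liou}, applied to the difference, proves (\ref{N}).

Now expand in powers of $t$. The Taylor coefficients of $E$, $\xi $, $N$ and
$\Gamma (\xi ,E)$ belong to $\mathcal{R}$, and those of $K$ are Laurent
polynomials in $p$. Let $h(t)\in \mathcal{R}$ be the series given by the
symbol $\hat{f}(t)$. By (\ref{symflow}), by (\ref{jac}) with $\mu =t$, and by
(\ref{N}), we have in $\mathcal{R}[[t]]$
\[
\partial _{t}h=\{\Gamma (\xi ,E),h\}+\{N,h\}=\{K,h\}.
\]
This is equation (\ref{transport}). It determines all Taylor coefficients in
$t$ recursively from the Laurent polynomial $h(0)=f(0)$. So $f_{j}$ and
$h_{j}$ have the same Taylor series in $t$, for every $j$. Both are analytic
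on $(-\varepsilon ,\varepsilon )$, hence they are equal. In particular
$f_{j}=0$ for large $j$. Since $f(t)$ is real, it is a polynomial integral.

In the case (\ref{GB}), $\Gamma $ is a polynomial independent of $t$, and the
same proof works with powers of $t-t_{0}$.
\end{proof}

\section{A system with an integral of arbitrary degree}

Let $g_{0}$ be a metric of revolution, that is, $\lambda =\lambda _{0}(\rho )$
with $\rho =|z|^{2}$. Given $n\geq 3$, put
\[
r=1\ \text{ for odd }n,\qquad r=2\ \text{ for even }n,\qquad k=n-r.
\]
Our system has the Lagrangian (\ref{L}), where $\lambda $ solves (\ref{flow})
with $\Gamma $ given by (\ref{GA}).

\begin{theorem}
\label{main}Let $g_{0}$ be any real-analytic metric of revolution on $S^{2}$
with a non-closed geodesic, and let $n\geq 3$. For every sufficiently small
$t\neq 0$, the real-analytic metric $g_{t}$ has the following properties.
\begin{enumerate}
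\item Its geodesic flow is analytically conjugate to that of $g_{0}$. In
particular it has non-closed geodesics.
\item It has an integral $F$, independent of $H$, which is a homogeneous
polynomial of degree $n$ in the momenta.
\item Every integral polynomial in the momenta is a polynomial in $H$ and
$F$. In particular there is no complementary integral of degree less than
$n$.
\end{enumerate}
\end{theorem}

\begin{proof}
Statement 1 is Proposition \ref{conj}.

\emph{Statement 2.} The metric $g_{0}$ has the Clairaut integral
$\ell =i(zp-\bar{z}\lambda _{0}/p)$. By (\ref{decay}), the coefficients of
$\ell -i\xi E$ tend to $0$ as $z\rightarrow \infty $. So $\ell =i\xi E$ by
Lemma \ref{liou}. Put
\begin{equation}
\hat{F}(t)=(i\xi )^{r}W,\qquad W=E^{r}+tE^{n}.  \label{F}
\end{equation}
Then $\hat{F}(0)$ is the symbol of $\ell ^{r}$. Write $\Gamma =\xi \psi $,
where $\psi =(W^{1/r}-E)/kt$. Equation (\ref{symflow}) becomes
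\[
r\psi ^{\prime }W-\psi W^{\prime }=E^{n},
\]
where a prime means $\partial _{E}$. The term $W^{1/r}$ of $\psi $
contributes zero to the left-hand side. The other term contributes
$(EW^{\prime }-rW)/kt=E^{n}$, so the equation holds.

By Proposition \ref{key}, $F=\ell ^{r}\circ \Psi _{t}^{-1}$ is a polynomial
integral with the symbol (\ref{F}). Its leading term is
\begin{equation}
i^{r}t\,z^{r}p^{n},  \label{lead}
\end{equation}
and it contains only powers $p^{j}$ with $j\equiv n\pmod 2$. It therefore
extends to a homogeneous polynomial of degree $n$. It is analytic and not
constant on $\Sigma _{t}$, hence independent of $H$.

\emph{Statement 3.} Fix $t\neq 0$. Let $Q$ be a polynomial integral of
$g_{t}$, with symbol $\hat{Q}=\sum_{b}\xi ^{b}c_{b}(E)$. By Lemma \ref{comm},
$\{Q,F\}=0$. Comparing powers of $\xi $ we get
\[
r\,c_{b}^{\prime }W=b\,c_{b}W^{\prime }\qquad \text{for every }b.
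\]
Since $r$ divides $n$, there is a formal series $U$ in descending powers of
$E$ with $U^{r}=W$. Then $(c_{b}U^{-b})^{\prime }=0$, so $\hat{Q}$ is a
polynomial in $i\xi U$ with constant coefficients. For $r=1$ this says that
$Q$ is a polynomial in $F$.

For $r=2$ it says that $\hat{Q}=A(\hat{F})+i\xi U\,B(\hat{F})$ with
polynomials $A,B$. Hence
\begin{equation}
(Q-A(F))^{2}=F\,B(F)^{2},  \label{square}
\end{equation}
which is an identity between Laurent polynomials in $p$. By (\ref{decay}),
the coefficients of $z^{-2}F$ tend to those of $-p^{2}(1+tp^{k})$ as
$z\rightarrow \infty $. So for large $|z|$ the function $F$ has a simple zero
$p\neq 0$. If $B\neq 0$, the right-hand side of (\ref{square}) vanishes there
to an odd order, which is impossible for a square. Thus $B=0$.

In both cases $Q=\sum A_{j}F^{j}$ on $\Sigma _{t}$, with real constants
$A_{j}$. Suppose $Q$ is a homogeneous polynomial of degree $d$. Comparing
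degrees and parities shows that only terms with $d-nj$ even and non-negative
occur. Then $Q=\sum A_{j}F^{j}(2H)^{(d-nj)/2}$ on $T^{\ast }S^{2}$. The
homogeneous components of any polynomial integral are integrals, so the proof
is complete.
\end{proof}

For example, let $n=3$ or $4$, so that $k=2$. At $t=0$ we have
$\Gamma =\xi E^{3}/2r$ and
$\sigma =(zE)^{-1}\int_{0}^{\rho }\lambda _{0}+O(E^{-3})$. This gives
$G_{1}=\frac{\bar{z}}{2r}\bigl(\frac{2}{\rho }\int_{0}^{\rho }\lambda
_{0}-3\lambda _{0}\bigr)$. The Lagrangians with a cubic ($r=1$) and a quartic
($r=2$) integral therefore begin with
\[
L=2\left[ \lambda _{0}+\frac{t}{r}\re(z^{2})\,\frac{d}{d\rho }
\left( \frac{2\lambda _{0}}{\rho }\int_{0}^{\rho }\lambda _{0}
-3\lambda _{0}^{2}\right) +O(t^{2})\right] \dot{z}\dot{\bar{z}}.
\]

\section{Two systems obtained by raising the degree}

In this section $\Gamma =E^{m}/m$, with $m\geq 3$ odd. The solution of
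(\ref{symflow}) is
\begin{equation}
\hat{f}(t)(\xi ,E)=\hat{f}(0)(\xi +tE^{m-1},E).  \label{shift}
\end{equation}
It is a symbol whenever $\hat{f}(0)$ is one. We apply Lemma \ref{symb} and
Proposition \ref{key} with the initial values $0$ and $t$. They show that
\emph{$\Psi _{t}$ induces a bijection between the polynomial integrals of
$g_{0}$ and those of $g_{t}$.}

\subsection{The first system}

Here $g_{0}$ is any analytic metric on $S^{2}$ with a polynomial integral $F$
of degree $d\geq 1$. It may be, for instance, any Jacobi metric of the
reversible systems in \cite{ycom} which is analytic on the sphere. The
leading coefficient of $F$ defines a non-zero holomorphic section
$F_{d}\,\partial _{z}^{d}$ of the $d$-th power of the tangent bundle. We
place $\infty $ at a point where this section does not vanish. Then $F_{d}$
is a polynomial in $z$ of degree exactly $2d$.

\begin{theorem}
\label{raise}For small $t\neq 0$, the function $F\circ \Psi _{t}^{-1}$ is a
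polynomial integral of degree $(2m-1)d$ of the analytic metric $g_{t}$. If
$g_{0}$ has a non-closed geodesic, then the degree of every polynomial
integral is multiplied by $2m-1$, and so is the lowest degree of a
complementary integral.
\end{theorem}

\begin{proof}
In the notation of Lemma \ref{symb}, the term $q_{j}(\xi +tE^{m-1})E^{j}$ has
degree at most $2d(m-1)+j$ in $E$. Equality holds for $j=d$, which proves the
first statement.

Suppose that $g_{0}$ has a non-closed geodesic, and let $f$ be a polynomial
integral of degree $e\geq 1$. By Lemma \ref{comm}, $\{f,F\}=0$. The highest
term of this equation is $e\,f_{e}F_{d}^{\prime }=d\,f_{e}^{\prime }F_{d}$.
So $f_{e}$ has degree exactly $2e$ in $z$, and the first statement applies to
$f$.
\end{proof}

\subsection{The second system}

Now let $g_{0}$ be the round metric, $\lambda =(1+|z|^{2})^{-2}$.

\begin{theorem}
\label{super}For odd $m\geq 3$ and small $t\neq 0$, the analytic metric
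$g_{t}$ has polynomial integrals of degrees $m$ and $2m-1$ which, together
with $H$, are functionally independent. It has no complementary polynomial
integral of degree less than $m$. In particular it has no non-zero Killing
field.
\end{theorem}

\begin{proof}
The Killing fields of $g_{0}$ give three complex integrals. By Lemma
\ref{liou}, (\ref{decay}) and the relation $J_{+}J_{-}=1+J_{0}^{2}$, their
symbols are
\[
J_{+}=p+\bar{z}^{2}\bar{p}=E,\quad J_{0}=zp-\bar{z}\bar{p}=\xi E,\quad
J_{-}=\bar{p}+z^{2}p=\xi ^{2}E+E^{-1}.
\]
The real integrals $iJ_{0}$ and $J_{+}+J_{-}$ are independent on
$\Sigma _{0}$. By (\ref{shift}), their images have degrees $m$ and $2m-1$.

Let $f$ be a non-constant polynomial integral of $g_{0}$. On a space of
constant curvature every such integral is a polynomial in the linear ones
\cite{tho}. So $f$ is a linear combination of the products
$J_{+}^{b}J_{0}^{c}$ with $b,c\geq 0$ and $J_{-}^{b}J_{0}^{c}$ with
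$b\geq 1$, $c\geq 0$.

Give $E$ the weight $1$ and $\xi $ the weight $m-1$. The terms of highest
weight in these products are $\xi ^{c}E^{b+c}$ and $\xi ^{2b+c}E^{b+c}$. They
are pairwise distinct, so the products are linearly independent and these
terms do not cancel. Hence the part $P_{0}$ of $\hat{f}$ of highest weight
$D\geq 1$ is a polynomial divisible by $E$. The substitution (\ref{shift})
preserves weights. So the part of $\hat{f}(t)$ of highest weight is
$P_{t}=P_{0}(\xi +tE^{m-1},E)$, which is also divisible by $E$.

Suppose that $f(t)$ has degree less than $m$. The exponents of $E$ in $P_{t}$
then lie between $1$ and $m-1$, and they are all congruent to $D$ modulo
$m-1$. So $P_{t}$ is a single monomial $\gamma \,\xi ^{b}E^{j}$. It follows
that $P_{0}=\gamma (\xi -tE^{m-1})^{b}E^{j}$ contains $E^{D}$. Thus
$J_{+}^{D}$ occurs in $f$. As $f$ is real, its conjugate $J_{-}^{D}$ occurs
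too. But $J_{-}^{D}$ has weight $(2m-1)D>D$, a contradiction.
\end{proof}

\section{Comparison with the systems of Yehia and Valent}

We close with three remarks on Theorem \ref{main}.

\begin{enumerate}
\item \emph{For every $n\geq 3$ the family has infinitely many essential
parameters.}

Take $g_{0}$ such that the length of the parallels has only non-degenerate
critical points, with exactly $\nu $ local minima (necks) of distinct
lengths. The necks are hyperbolic closed geodesics, so $g_{0}$ has non-closed
geodesics. They are the only prime hyperbolic ones. Indeed, the other
geodesic parallels lie in positive curvature, and the remaining closed
geodesics come in families. By statement 1 of the theorem, the set of these
$\nu $ lengths is an isometry invariant of $g_{t}$.

Multiply $\lambda _{0}$ by $\exp \sum_{i<\nu }\mu _{i}x_{3}^{i}$, where
$x_{3}=(\rho -1)/(\rho +1)$. At $\mu =0$, the derivatives of the logarithms
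of the lengths in the $\mu _{i}$ form one half of a non-singular Vandermonde
matrix. So the $\nu $ invariants fill an open subset of $\mathbb{R}^{\nu }$,
and $\nu $ is arbitrary.

\item \emph{For $n=3,4$ and $t\neq 0$, the pair $(g_{t},F)$ is not a special
case of the systems discussed in \cite{ycom}, even locally.}

Yehia's construction \cite{ycubic,ymaster} uses isothermal coordinates
$w=x+iy$ in which the leading coefficient of the integral is constant.
Consider the reversible Lagrangians listed in \cite{ycom}, at any energy. In
these coordinates the conformal factor $\Lambda $ of the Jacobi metric is a
sum of at most four products $u(x)v(y)$. Hence
\begin{equation}
\det \bigl(\partial _{x}^{i}\partial _{y}^{j}\Lambda \bigr)_{0\leq i,j\leq 4}
=0.  \label{wr}
\end{equation}

For our system, (\ref{lead}) forces $w=Cz^{1-r/n}$ up to a translation, and
$\Lambda =\mathrm{const}\cdot |z|^{2r/n}\lambda $. If (\ref{wr}) held on an
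open set, it would hold on the universal cover of $\C\setminus \{0\}$, by
analyticity. Put $\kappa =(2n-r)/(n-r)$. As $T\rightarrow \infty $, the
function $T^{2\kappa }\Lambda (Tw)$ converges locally, with all derivatives,
to a positive multiple of $(x^{2}+y^{2})^{-\kappa }$. So (\ref{wr}) would
hold for this limit, which is a positive multiple of
\[
\int_{0}^{\infty }s^{\kappa -1}e^{-sx^{2}}e^{-sy^{2}}\,ds.
\]
At $x=y>0$ the matrix in (\ref{wr}) is then the Gram matrix of the linearly
independent functions $s\mapsto \partial _{x}^{i}e^{-sx^{2}}$. Its
determinant is positive, a contradiction.

\item \emph{The larger family is less explicit.}

Yehia's systems are given in closed form, include potentials, and are
integrable at every energy. Ours are geodesic flows, given by power series in
$t$ that converge for small $t$. The Maupertuis principle introduces a
potential only on one energy level. We make no claim about systems with a
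non-constant potential that are integrable at all energies.
\end{enumerate}

\section{Appendix}

Here we prove Lemma \ref{eik} and Proposition \ref{exist}.

\subsection{Spaces of analytic functions}

Expand a complex function on the unit sphere in spherical harmonics,
$f=\sum_{l}f^{(l)}$. Let $\Vert \cdot \Vert _{L^{2}}$ refer to the normalized
area. For $0<s\leq 1$, let $B_{s}$ be the Banach space with the norm
\[
\Vert f\Vert _{s}=2\sum_{l}(2l+1)e^{sl}\Vert f^{(l)}\Vert _{L^{2}}.
\]
A function on the sphere is analytic exactly when its harmonic components
decay exponentially, that is, when it belongs to some $B_{s}$. We have
$\sup |f^{(l)}|\leq \sqrt{2l+1}\,\Vert f^{(l)}\Vert _{L^{2}}$, and so
$\sup |f|\leq \Vert f\Vert _{s}$.

Let $f,h$ be harmonics of degrees $l\leq l^{\prime }$. Their product has at
most $2l+1$ components, of degrees at most $l+l^{\prime }$. By the
Cauchy--Schwarz inequality, the sum of the $L^{2}$ norms of these components
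is at most $(2l+1)\Vert f\Vert _{L^{2}}\Vert h\Vert _{L^{2}}$. Since
$2(l+l^{\prime })+1\leq 2(2l^{\prime }+1)$, summation gives
\[
\Vert fh\Vert _{s}\leq \Vert f\Vert _{s}\Vert h\Vert _{s}\qquad
\text{for all }f,h\in B_{s}.
\]

The complex conformal fields $\partial _{z}$ and $z\partial _{z}$ are
combinations of the three rotation fields, with coefficients affine in the
Cartesian coordinates. So each of them maps harmonics of degree $l$ to sums
of harmonics of degrees $l-1,l,l+1$, with $L^{2}$ norm $O(l)$. This has two
consequences. Write $\omega =(1+|z|^{2})^{-2}$, so that $\lambda =\omega a$.

First, the operators
\begin{align*}
D_{0}f &=\omega ^{-1}\partial _{z}(\omega f)
=f_{z}-\frac{2\bar{z}}{1+|z|^{2}}f, \\
D_{1}f &=\omega ^{-1}\partial _{z}(\omega zf)
=zf_{z}+\frac{1-|z|^{2}}{1+|z|^{2}}f
\end{align*}
satisfy, with an absolute constant $C$,
\begin{equation}
\Vert D_{i}f\Vert _{s^{\prime }}\leq \frac{C}{s-s^{\prime }}\Vert f\Vert _{s}
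\qquad (0<s^{\prime }<s\leq 1).  \label{loss}
\end{equation}

Second, let $\Delta =\omega ^{-1}\partial _{z}\partial _{\bar{z}}$ be the
round Laplacian, with eigenvalues $-l(l+1)$, and put
\[
\mathcal{C}f=\partial _{z}\Delta ^{-1}(f-f^{(0)})
+\frac{\bar{z}}{1+|z|^{2}}f^{(0)},\qquad
\mathcal{B}=\partial _{z}\mathcal{C}.
\]
Then $\mathcal{C}$ and $\mathcal{B}$ are bounded on $B_{s}$ by a constant
$c\geq 1$ independent of $s$. Moreover
$\partial _{\bar{z}}\mathcal{C}f=\omega f$, and $\mathcal{C}f$ vanishes at
$z=\infty $.

\subsection{Proof of Lemma \ref{eik}}

Let $\Vert a\Vert _{s}<M$, where $a$ may be complex, and put $R^{2}=16cM$. We
seek $\sigma $ in the form $E^{-1}\mathcal{C}\beta $. Then (\ref{HJ}) becomes
\[
\beta =a-E^{-2}\beta \,\mathcal{B}\beta .
\]
For $|E|\geq R$, the right-hand side maps the ball
$\Vert \beta \Vert _{s}\leq 2M$ into itself, with Lipschitz constant at most
$4cM/R^{2}=1/4$. It remains a contraction for slightly smaller $|E|$. The
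fixed point is a uniform limit of polynomials in $(a,E^{-2})$, so it is
holomorphic in these variables. Finally,
$\Vert \sigma _{z}\Vert _{s}\leq 2cM/R=R/8$ and
$\sup |\lambda |\leq M\leq R^{2}$. This gives all the assertions. \qed

\subsection{Proof of Proposition \ref{exist}}

We use the abstract Cauchy--Kovalevskaya theorem of Nirenberg and Nishida
\cite{nir,nis}, in its holomorphic form.

\begin{quote}
Let $B_{s}$, $0<s\leq s_{0}$, be Banach spaces with
$B_{s}\subset B_{s^{\prime }}$ and
$\Vert \cdot \Vert _{s^{\prime }}\leq \Vert \cdot \Vert _{s}$ for
$s^{\prime }<s$, and let $a_{0}\in B_{s_{0}}$. Suppose that, for all
$s^{\prime }<s$, the map $V$ is holomorphic from
$\{|t|<\tau \}\times \{\Vert a-a_{0}\Vert _{s}<1\}$ to $B_{s^{\prime }}$, and
that, with a fixed constant $C$,
\[
\Vert V(t,a)-V(t,b)\Vert _{s^{\prime }}\leq
\frac{C\Vert a-b\Vert _{s}}{s-s^{\prime }},\quad
\Vert V(t,a_{0})\Vert _{s^{\prime }}\leq \frac{C}{s_{0}-s^{\prime }}.
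\]
Then, for some $\delta >0$, the problem $\partial _{t}a=V(t,a)$,
$a(0)=a_{0}$, has a unique solution which, for each $s<s_{0}$, is holomorphic
in $|t|<\delta (s_{0}-s)$ with values in the ball
$\Vert a-a_{0}\Vert _{s}<1$.
\end{quote}

Let $a_{0}\in B_{s_{0}}$ describe the metric $g_{0}$, and put
$M=\Vert a_{0}\Vert _{s_{0}}+2$. This fixes $R$. Write
$\Gamma =\xi \psi (E,t)+\chi (E,t)$, and choose $\tau $ so that $\psi $ and
$\chi $ are holomorphic for $|E|\leq 5R$, $|t|\leq \tau $. Changing the
variable from $p$ to $E$ in Cauchy's formula gives $G_{1}=zu_{1}+u_{0}$,
where
\[
u_{1}=\frac{1}{2\pi i}\oint \frac{\psi \,S_{zE}}{S_{z}^{2}}\,dE,\qquad
u_{0}=\frac{1}{2\pi i}\oint
\frac{(\sigma _{E}\psi +\chi )\,S_{zE}}{S_{z}^{2}}\,dE,
\]
and the integrals are over $|E|=3R$. On this circle $S_{z}=E+\sigma _{z}$ is
inverted in $B_{s}$ by a geometric series. So $au_{0}$ and $au_{1}$ are
holomorphic $B_{s}$-valued functions on $|t|<\tau $, $\Vert a\Vert _{s}<M$,
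bounded independently of $s\leq s_{0}$. By Cauchy's estimates they are
Lipschitz in $a$ on the ball $\Vert a-a_{0}\Vert _{s}<1$, uniformly in $s$
and $t$.

Put
\[
V_{1}(t,a)=D_{0}(au_{0})+D_{1}(au_{1}),\qquad
V(t,a)=V_{1}(t,a)+\overline{V_{1}(\bar{t},\bar{a})}.
\]
For real $t$ and $a$, equation (\ref{flow}) is $\partial _{t}a=V(t,a)$. By
(\ref{loss}), $V$ satisfies the hypotheses of the theorem. The solution is
real for real $t$, by uniqueness, and it is positive for small $t$. Both $a$
and $\sigma $ are holomorphic in $t$ with values in $B_{s_{0}/2}$, hence
jointly analytic in all their arguments. \qed

\end{document}
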